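\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,tikz-cd}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\Z}{\mathscr{Z}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\ev}{\operatorname{ev}}
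\newcommand{\id}{\operatorname{id}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Perf}{\operatorname{Perf}}

\title{Algebraic \(K\)-theory of \(\Z\)-stable C*-algebras up to homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rosenberg's conjectures predict that parts of the algebraic \(K\)-theory of
C*-algebras are invariant under continuous homotopy. For C*-algebras that
absorb the Jiang--Su algebra, we determine in every degree what homotopy does
to algebraic \(K\)-theory. A class is null-homotopic if and only if its
topological class vanishes, and the solidification of nonconnective algebraic
\(K\)-theory is periodic operator \(K\)-theory. The latter follows from a
general result: On these algebras, every exact homotopy invariant functor is
automatically stable under tensoring with the compact operators, and hence
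satisfies Bott periodicity.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

In this paper, C*-algebras are complex and need not be unital or separable.
The symbols \(K\) and \(K^{\tp}\) denote nonconnective algebraic \(K\)-theory
and operator \(K\)-theory, and \(\K\) denotes the compact operators on
\(\ell^2\). Rosenberg~\cite{Rosenberg97} conjectured that
\begin{equation}\label{e:hinv}
  K_n(A)\to K_n(\C([0,1];A))
\end{equation}
is bijective for \(n\leq0\), and that the comparison map \(K(A)\to K^{\tp}(A)\)
is bijective with finite coefficients in nonnegative degrees;
see~\cite[Conjecture~1.2]{AokiSolid}.

Aoki~\cite{AokiFirst} proved that \eqref{e:hinv} is bijective for \(n=-1\),
even for Banach rings. The negative \(K\)-groups of commutative C*-algebras
were computed by Cortiñas--Thom~\cite{CortinasThom}. The comparison map is an
equivalence for stable algebras by Karoubi~\cite{Karoubi} and
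Suslin--Wodzicki~\cite{SW}, and for properly infinite algebras by
Cortiñas--Phillips~\cite{CortinasPhillips}. These last two results concern
algebras without tracial states. They do not apply to the CAR algebra or to
irrational rotation algebras, for which the comparison map already has a large
kernel in degree~\(1\).

We treat the C*-algebras \(A\) that are \emph{\(\Z\)-stable}, i.e., satisfy
\(A\simeq A\otimes\Z\) for the Jiang--Su algebra \(\Z\) of~\cite{JiangSu}.
This class contains the two examples above and all the simple algebras covered
by the Elliott classification theorem. We call a class in \(K_n(A)\)
\emph{null-homotopic} if it is the value at \(1\) of a class in
\(K_n(\C([0,1];A))\) whose value at \(0\) vanishes. Such a class is clearly
killed by the comparison map. We prove the converse:

\begin{Theorem}\label{kernel}
Let \(A\) be a \(\Z\)-stable C*-algebra and \(n\) any integer. Then the kernel
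of
\[
  K_n(A)\to K_n^{\tp}(A)
\]
consists exactly of the null-homotopic classes. When \(n\) is odd, this map is
also surjective.
\end{Theorem}

Thus every odd algebraic \(K\)-group of \(A\), positive or negative, becomes
\(K_1^{\tp}(A)\) after dividing by homotopy. The theorem also identifies the
obstruction to homotopy invariance in each degree:

\begin{corollary}\label{equiv}
Fix an integer \(n\). The map \eqref{e:hinv} is bijective for all
\(\Z\)-stable \(A\) if and only if \(K_n(A)\to K_n^{\tp}(A)\) is injective for
all \(\Z\)-stable \(A\).
\end{corollary}

Homotopy invariance can also be enforced on the whole spectrum.
In~\cite{AokiSolid}, Aoki regards \(K(A)\) as a condensed spectrum and studies
its solidification \(K(A)^{\sol}\). He proves that one gets \(K^{\tp}(A)\)
after inverting the Bott element~\(\beta\). For \(K(A)^{\sol}\) itself, he
obtains discreteness only under a conjectural hypothesis on the negative
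\(K\)-groups; see~\cite[Remark~1.3]{AokiSolid}. We compute it unconditionally:

\begin{Theorem}\label{solid}
For a \(\Z\)-stable C*-algebra \(A\), the condensed spectrum \(K(A)^{\sol}\)
is discrete and canonically equivalent to \(K^{\tp}(A)\).
\end{Theorem}

\begin{remark}\label{sharp}
In other words, \(\beta\) is already invertible, and the ``integral
cohomology'' \(\cofib(\beta)\) proposed in~\cite[Remark~1.3]{AokiSolid}
vanishes on \(\Z\)-stable algebras. Some hypothesis is necessary: The spectrum
\(K(\CC)^{\sol}\) is connective. The reason for the difference is that the
rank of a projection is an integer for \(\CC\), whereas in \(\Z\) the rank of
a positive element can vary continuously.
\end{remark}

We obtain Theorem~\ref{solid} from a statement that does not mention algebraic
\(K\)-theory. By a \emph{homology theory} we mean a functor from C*-algebras
to a stable \(\infty\)-category that carries short exact sequences to fiber
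sequences and homotopic \(*\)-homomorphisms to homotopic morphisms. We assume
neither continuity nor invariance under passing to matrices.

\begin{Theorem}\label{stable}
For any homology theory \(F\) and any \(\Z\)-stable C*-algebra \(A\), the
corner embedding induces an equivalence
\[
  F(A)\to F(A\otimes\K).
\]
Consequently, Bott periodicity \(F(\C_0(\RR^2;A))\simeq F(A)\) holds.
\end{Theorem}

\begin{remark}
Cuntz~\cite{Cuntz} derived Bott periodicity from exactness, homotopy
invariance, and \(\K\)-stability. Theorem~\ref{stable} says that the third
axiom is redundant on \(\Z\)-stable algebras. In particular, on separable
\(\Z\)-stable algebras, noncommutative stable homotopy theory and connective
\(E\)-theory in the sense of Thom~\cite{ThomThesis} both coincide with
\(E\)-theory; see Corollary~\ref{etheory} for a sharper statement.

The closest earlier results that we know are those of
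Cortiñas--Phillips~\cite{CortinasPhillips} and Mahanta~\cite{Mahanta} on
stabilization by properly infinite algebras such as \(\mathscr{O}_\infty\).
They rest on an embedding \(\K\to\mathscr{O}_\infty\). Because of the trace,
every \(*\)-homomorphism \(\K\to\Z\) is zero, so that method is unavailable.
\end{remark}

Both proofs use one construction. Take a positive element \(a\in\Z\) whose
spectral measure is the Lebesgue measure, and move a sharp cutoff across its
spectrum. This gives a path from \(0\) to \(1\) that is a projection except on
a piece of arbitrarily small rank. Such pieces are small enough that
infinitely many of them fit orthogonally inside~\(\Z\).

Several ingredients have precedents. Shrinking the unit along a strongly
continuous path is familiar from Popa--Takesaki~\cite{PopaTakesaki}. Replacing
strong approximation by approximation in rank is the idea of the
noncommutative Lusin theorem of Saitô~\cite{Saito}, which Thom~\cite{ThomRank}
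applied in homological algebra. That elements of asymptotically zero trace lie
in stable subalgebras goes back to Hjelmborg--Rørdam~\cite{HR} and
Schafhauser~\cite{Schafhauser}. The idea of studying \(K(A)\) through a
quotient by operators of finite rank is taken from~\cite{AokiFirst}.

\begin{remark}
We do not settle Rosenberg's conjectures themselves. Our results identify the
kernel of the comparison map but do not compute it. In particular, they do not
decide whether \eqref{e:hinv} is bijective for \(n=-2\), nor whether the
conjecture with finite coefficients holds.
\end{remark}

\subsection*{Organization}

Section~\ref{s:z} collects the facts about \(\Z\) that we need.
Section~\ref{s:defect} expresses the cofiber of the comparison map as the
\(K\)-theory of a ring. In Section~\ref{s:null}, we contract this ring and
prove Theorem~\ref{kernel}. Section~\ref{s:stable} proves
Theorem~\ref{stable} and is independent of Sections~\ref{s:defect}
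and~\ref{s:null}. In Section~\ref{s:solid}, we deduce Theorem~\ref{solid}.

\section{Recollection: the Jiang--Su algebra}\label{s:z}

The algebra \(\Z\) is simple, separable, unital, and nuclear. It has a unique
tracial state \(\tau\) and satisfies \(\Z\otimes\Z\simeq\Z\);
see~\cite{JiangSu}. For a C*-algebra \(B\), we write
\(\iota\colon B\to\Z\otimes B\) for the map \(b\mapsto1\otimes b\).

\begin{lemma}\label{heq}
If \(A\) is \(\Z\)-stable, then \(\iota\colon A\to\Z\otimes A\) is a homotopy
equivalence.
\end{lemma}

\begin{proof}
Every unital endomorphism of \(\Z\) is homotopic to the identity
by~\cite[Theorem~2.2]{DadarlatWinter}; the \(K_1\)-injectivity assumed there
holds by~\cite{Winter}. Since \(\Z\otimes\Z\simeq\Z\), the claim holds for
\(A=\Z\). It then holds for any algebra isomorphic to \(\Z\otimes A'\) by
tensoring with \(A'\).
\end{proof}

The \emph{rank} of \(z\in\Z\) is
\[
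  d(z)=\lim_{k\to\infty}\tau\bigl((z^*z)^{1/k}\bigr).
\]
This is the trace of the support projection of \(z\) in the weak closure of
\(\Z\) with respect to \(\tau\). Hence we have \(d(z^*)=d(z)\),
\(d(z+w)\leq d(z)+d(w)\), and \(d(zw)\leq\min(d(z),d(w))\).

By~\cite[Theorem~2.1]{Rordam04}, there is a positive contraction \(a\in\Z\)
satisfying
\[
  \tau(f(a))=\int_0^1f(s)\,ds
\]
for all \(f\in\C([0,1])\). We fix such an \(a\) throughout. The rank of
\(f(a)\) is the Lebesgue measure of \(\{s\in[0,1]\mid f(s)\neq0\}\).

The following is a standard consequence of Rørdam's comparison theorem:

\begin{proposition}\label{compare}
Let \(Y\) be a compact Hausdorff space, and let \(c\) and \(e\) be positive
elements of \(B=\C(Y;\Z)\) satisfying
\[
  \sup_{y\in Y}d(c(y))<\inf_{y\in Y}d(e(y)).
\]
Then for any \(\epsilon>0\), there is \(x\in\overline{eB}\) with
\(x^*x=(c-\epsilon)_+\).
\end{proposition}

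\begin{proof}
Let \(D\) be a normalized dimension function on \(B\). Its lower
semicontinuous regularization \(b\mapsto\sup_{\delta>0}D((b-\delta)_+)\) is
the dimension function \(d_\sigma\) of a quasitrace \(\sigma\);
see~\cite[Proposition~4.1]{Rordam92} and~\cite[Theorem~II.2.2]{BH}. Since
\(B\) is nuclear, \(\sigma\) is a trace~\cite{Haagerup}, and so it is
\(\mu\otimes\tau\) for a probability measure \(\mu\) on \(Y\). Therefore, for
\(\delta>0\), we get
\[
  D((c-\delta)_+)\leq\int d(c(y))\,d\mu<\int d(e(y))\,d\mu\leq D(e).
\]
The element \(e\) is full, as it vanishes nowhere and \(\Z\) is simple. The
Cuntz semigroup of \(B\) is almost unperforated
by~\cite[Theorem~4.5]{Rordam04}. Hence~\cite[Proposition~3.2]{Rordam04} shows
that \((c-\delta)_+\) is Cuntz subequivalent to \(e\) for every \(\delta\),
and thus so is \(c\). By~\cite[Proposition~2.4]{Rordam92}, we can write
\((c-\epsilon)_+=r^*(e-\eta)_+r\) for some \(r\in B\) and \(\eta>0\). We take
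\(x=(e-\eta)_+^{1/2}r\).
\end{proof}

\section{The cofiber of the comparison map}\label{s:defect}

For a complex algebra \(B\), we write \(B^+\) for its unitization and \(K(B)\)
for the fiber of \(K(B^+)\to K(\CC)\). We use the following
from~\cite[Corollary~10.4 and Theorem~10.9]{SW} and~\cite{Karoubi}:

\begin{theorem}[Karoubi, Suslin--Wodzicki]\label{sw}
The functor \(K\) carries short exact sequences of C*-algebras to fiber
sequences. For any C*-algebra \(B\) and any integer \(n\), the comparison map
\(K_n(B\otimes\K)\to K_n^{\tp}(B\otimes\K)\simeq K_n^{\tp}(B)\) is bijective.
\end{theorem}

So the comparison map for \(B\) is identified with the map induced by the
corner embedding \(B\to B\otimes\K\). We set
\[
  D(B)=\cofib(K(B)\to K(B\otimes\K)).
\]
The functor \(D\) also carries short exact sequences to fiber sequences, and
we have a natural exact sequence
\begin{equation}\label{e:les}
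  \pi_{n+1}D(B)\xrightarrow{\partial}K_n(B)\to K_n^{\tp}(B)\to\pi_nD(B).
\end{equation}

\begin{definition}
Let \((e_{ij})_{i,j\geq0}\) be the matrix units of \(\K\). For a unital
C*-algebra \(B\), we write \(\mathscr{F}(B)\) for the \emph{algebraic} ideal
of \(B\otimes\K\) generated by \(1\otimes e_{00}\), and we put
\[
  Q(B)=(B\otimes\K)/\mathscr{F}(B).
\]
\end{definition}

Note that \(\mathscr{F}(B)\) is self-adjoint and is also an ideal of the
multiplier algebra of \(B\otimes\K\). We prove the following:

\begin{theorem}\label{dq}
For a unital C*-algebra \(B\), there is an equivalence \(D(B)\simeq K(Q(B))\),
which is natural in unital \(*\)-homomorphisms.
\end{theorem}

In positive degrees, the quotient by an idempotent has to be derived in
general. The next lemma shows that this is unnecessary for C*-algebras:

\begin{lemma}\label{flat}
Let \(e\) be a projection in a C*-algebra \(R\). Then \(Re\) is a flat right
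\(eRe\)-module, and the multiplication map \(Re\otimes_{eRe}eR\to R\) is
injective.
\end{lemma}

\begin{proof}
Let \(\xi\) be a row of \(m\) elements of \(Re\), and put
\(\lvert\xi\rvert=(\xi^*\xi)^{1/2}\in\Mat_m(eRe)\). The rows
\(\xi(\lvert\xi\rvert^{1/2}+1/k)^{-1}\) converge in norm to a row \(\xi'\) of
elements of \(Re\), which satisfies \(\xi=\xi'\lvert\xi\rvert^{1/2}\).

Suppose that a column \(\eta\) of elements of \(eR\) satisfies \(\xi\eta=0\).
The C*-identity gives \(\lvert\xi\rvert\eta=0\) and then
\(\lvert\xi\rvert^{1/2}\eta=0\). Hence
\(\xi\otimes\eta=\xi'\otimes\lvert\xi\rvert^{1/2}\eta=0\), which proves the
injectivity. When \(\eta\) has entries in \(eRe\), the same two identities
verify the equational criterion for flatness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dq}]
Put \(R=(B\otimes\K)^+\) and \(e=1\otimes e_{00}\), so that \(eRe=B\) and
\(R/ReR=Q(B)^+\). The thick subcategory of \(\Perf(R)\) generated by \(Re\) is
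\(\Perf(B)\). The idempotent completion of the Verdier quotient by it is
\(\Perf(R')\), where \(R'\) is an \(R\)-algebra with underlying module
\[
  \cofib\bigl(Re\otimes^{\mathrm{L}}_{eRe}eR\to R\bigr).
\]
By Lemma~\ref{flat}, we have \(R'\simeq R/ReR\). Since \(K\) is a localizing
invariant~\cite{BGT}, we get a natural fiber sequence
\[
  K(B)\to K((B\otimes\K)^+)\to K(Q(B)^+).
\]
The second map is compatible with the augmentations to \(K(\CC)\). Passing to
the fibers of the augmentations gives the claim.
\end{proof}

\section{Null-homotopic classes}\label{s:null}

In this section, we show that the map \(Q(B)\to Q(\Z\otimes B)\) is itself
null-homotopic, and we derive Theorem~\ref{kernel} from this.

\begin{theorem}\label{contract}
For a unital C*-algebra \(B\), there is a homomorphism of complex algebras
\[
  \Phi\colon Q(B)\to Q(\C([0,1];\Z\otimes B))
\]
satisfying \(Q(\ev_0)\circ\Phi=0\) and \(Q(\ev_1)\circ\Phi=Q(\iota)\).
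\end{theorem}

We first set up the notation for its proof. Let \(r\in\C([0,1];\Z)\) be the
self-adjoint element \(r(t)=3t-1-a\). For \(i\geq0\), put
\(\delta_i=2^{-i-3}\) and
\[
  g_i(s)=\min(1,\max(0,s/\delta_i)).
\]
Choose a continuous function \(k_i\colon\RR\to[0,2]\) that equals \(2\) on
\([0,\delta_i]\) and vanishes outside \((-\delta_i,2\delta_i)\). We define
positive contractions in \(\C([0,1];\Z)\) by
\[
  h_i=g_i(r),\qquad u_i=(k_i(r)-1)_+.
\]
We have \(h_i(0)=0\) and \(h_i(1)=1\). Wherever \((k_i-1)_+\) differs
from~\(1\), the function \(g_i\) agrees with the indicator function of
\((0,\infty)\). Therefore,
\begin{equation}\label{e:window}
  (1-u_i)h_i(1-h_j^2)(1-u_j)=0\qquad\text{for all \(i\) and \(j\)}.
\end{equation}
We write \(B'=\C([0,1];\Z)\otimes B\). The diagonal matrices
\[
  H=\sum_{i}h_i\otimes1\otimes e_{ii},\qquad
  U=\sum_{i}u_i\otimes1\otimes e_{ii}
\]
are commuting multipliers of \(B'\otimes\K\).

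\begin{lemma}\label{pack}
For any \(T\in B'\otimes\K\), both \(UT\) and \(TU\) lie in
\(\mathscr{F}(B')\).
\end{lemma}

\begin{proof}
Let \(b_i\in\Z\) be a continuous function of \(a\) that is positive on
\((2^{-i-1},2^{-i})\) and zero elsewhere. The elements \(b_i\) are mutually
orthogonal, and we have
\[
  d(k_i(r(t)))\leq3\delta_i<2^{-i-1}=d(b_i)
\]
for all \(t\). We apply Proposition~\ref{compare} to \(k_i(r)\) and the
constant function \(b_i\), with \(\epsilon=1\). This yields
\(x_i\in\C([0,1];\Z)\) with \(x_i^*x_i=u_i\) and \(x_i^*x_j=0\) for
\(i\neq j\).

Put \(X_N=\sum_{i<N}x_i\otimes1\otimes e_{0i}\) and
\(P_N=\sum_{i<N}1\otimes e_{ii}\). For \(M\leq N\), we have
\[
  (X_N-X_M)^*(X_N-X_M)=U(P_N-P_M)\leq1-P_M.
\]
Since \(\lVert(1-P_M)T\rVert\) tends to \(0\), the sequence \(X_NT\)
converges to an element \(W\in B'\otimes\K\). It satisfies
\(W=(1\otimes e_{00})W\) and \(W^*W=T^*UT\).

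Hence the polar decompositions in the bidual take the form
\(W=v\lvert W\rvert\) and \(U^{1/2}T=w\lvert W\rvert\). For \(p>0\), the
elements \(v\lvert W\rvert^p\) and \(w\lvert W\rvert^p\) belong to
\(B'\otimes\K\). Thus
\[
  U^{1/2}T
  =\bigl(w\lvert W\rvert^{1/4}\bigr)\bigl(v\lvert W\rvert^{1/4}\bigr)^*
   \,(1\otimes e_{00})\,\bigl(v\lvert W\rvert^{1/2}\bigr)
\]
lies in \(\mathscr{F}(B')\), and so does \(UT\). We get the claim for \(TU\)
by taking adjoints.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{contract}]
We regard \(B\otimes\K\) as a subalgebra of \(B'\otimes\K\) and consider the
linear map \(x\mapsto HxH\). It carries \(\mathscr{F}(B)\) into
\(\mathscr{F}(B')\), so it induces a linear map \(\Phi\colon Q(B)\to Q(B')\).
The values of \(\Phi\) at the endpoints are as required, since \(h_i(0)=0\)
and \(h_i(1)=1\).

It remains to check multiplicativity. For \(x\) and \(y\in B\otimes\K\), we
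have
\[
  HxyH-(HxH)(HyH)=TyH,\qquad\text{where }T=Hx(1-H^2).
\]
The \((i,j)\) entry of \((1-U)T(1-U)\) is
\((1-u_i)h_i(1-h_j^2)(1-u_j)\otimes x_{ij}\), which vanishes
by~\eqref{e:window}. Therefore \(T=UT+TU-UTU\), and this lies in
\(\mathscr{F}(B')\) by Lemma~\ref{pack}.
\end{proof}

We write \(\Cone(B)=\C_0((0,1];B)\) and \(S=\C_0((0,1))\). By
Theorem~\ref{sw}, a class in \(K_n(B)\) is null-homotopic if and only if it is
in the image of \(\ev_1\colon K_n(\Cone(B))\to K_n(B)\). In particular, such
classes form a subgroup.

\begin{corollary}\label{lift}
For any C*-algebra \(B\) and any integer \(n\), the image of
\(\iota_*\colon\pi_nD(B)\to\pi_nD(\Z\otimes B)\) is contained in the image of
\(\pi_nD(\Cone(\Z\otimes B))\).
\end{corollary}

\begin{proof}
Suppose first that \(B\) is unital and let \(\xi\in\pi_nD(B)\). By
Theorems~\ref{dq} and~\ref{contract}, the class
\(\Phi_*\xi\in\pi_nD(\C([0,1];\Z\otimes B))\) has the value \(0\) at \(0\) and
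the value \(\iota_*\xi\) at \(1\). It comes from the cone by exactness.

In general, we apply this to \(B^+\). The split extension \(B\to B^+\to\CC\)
exhibits \(D(B)\), \(D(\Z\otimes B)\), and \(D(\Cone(\Z\otimes B))\) as
compatible direct summands of the corresponding spectra for \(B^+\). We
project onto them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kernel}]
By Lemma~\ref{heq}, we can fix \(\rho\colon\Z\otimes A\to A\) such that
\(\rho\iota\) is homotopic to the identity.

Null-homotopic classes lie in the kernel since \(K^{\tp}\) is homotopy
invariant. Conversely, let \(x\) be in the kernel. By~\eqref{e:les}, we have
\(x=\partial\xi\) for some \(\xi\in\pi_{n+1}D(A)\). Corollary~\ref{lift} and
the naturality of \(\partial\) show that \(\iota_*x\) is null-homotopic, and
hence so is \(\rho_*\iota_*x\). The homotopy between \(\rho\iota\) and the
identity shows that \(x-\rho_*\iota_*x\) is null-homotopic as well. Therefore,
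\(x\) is null-homotopic.

Now let \(n\) be odd. We write \(\delta\) for the boundary maps of the
extensions
\[
  0\to S\otimes B\to\Cone(B)\to B\to0.
\]
The group \(K_n^{\tp}(S)\) is generated by \(\gamma=\delta b\), where \(b\)
generates \(K_{n+1}^{\tp}(\CC)\). Let \(\bar b\) be the image of \(b\) in
\(\pi_{n+1}D(\CC)\). The image of \(\iota_*\gamma\) in \(\pi_nD(S\otimes\Z)\)
is \(\delta\iota_*\bar b\). This vanishes, because \(\iota_*\bar b\) comes
from \(\Cone(\Z)\) by Corollary~\ref{lift}. Hence \(\iota_*\gamma\) lifts to a
class \(\tilde\gamma\in K_n(S\otimes\Z)\).

Any \(z\in K_n^{\tp}(A)\simeq K_1^{\tp}(A)\) is represented by a unitary, and
so it equals \(f_*\gamma\) for a \(*\)-homomorphism \(f\colon S\to\Mat_k(A)\).
By Theorem~\ref{sw} and Morita invariance for unital rings, we have
\(K_n(\Mat_k(A)\otimes\Z)\simeq K_n(\Z\otimes A)\). Under this identification,
\((f\otimes\id)_*\tilde\gamma\) is a lift of \(\iota_*z\). Its image under
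\(\rho_*\) is a lift of \(z\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{equiv}]
If \eqref{e:hinv} is bijective, every null-homotopic class vanishes, and
Theorem~\ref{kernel} gives the injectivity. Conversely, the cokernel of the
split injection \eqref{e:hinv} is \(K_n(\Cone(A))\). The algebra \(\Cone(A)\)
is \(\Z\)-stable and has vanishing \(K^{\tp}\), so injectivity for it forces
this cokernel to vanish.
\end{proof}

\section{Homology theories}\label{s:stable}

We prove Theorem~\ref{stable} by factoring the suspended unit of \(\Z\)
through an algebra that no homology theory can distinguish from
\(S\otimes\K\). We regard \(S\) as an ideal of \(\C_0(\RR)\); this inclusion
is a homotopy equivalence.

\begin{theorem}\label{factor}
There is an extension of separable nuclear C*-algebras
\[
  0\to\C_0([0,\infty)\times\RR;\Z)\to E\to S\otimes\K\to0
\]
together with \(*\)-homomorphisms \(\sigma\colon S\to E\) and
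\(\pi\colon E\to\C_0(\RR)\otimes\Z\) satisfying \(\pi\sigma(f)=f\otimes1\).
\end{theorem}

Let \(P\) be the algebra of bounded continuous functions
\([0,\infty)\to\C_0(\RR;\Z)\), and let \(I\) be the ideal of those vanishing
at infinity. We write \(c(\lambda,t)\in\Z\) for the values of \(c\in P\), and
\(\equiv\) for congruence modulo \(I\).

\begin{definition}
An element \(c\in P\) is \emph{thin} if
\(\sup_{t\in\RR}d(c(\lambda,t))\) tends to \(0\) as \(\lambda\to\infty\).
\end{definition}

Thin elements form a self-adjoint algebraic ideal of \(P\). Any thin element
can be moved off any other:

\begin{lemma}\label{move}
For thin positive elements \(b\) and \(c\in P\), there is a thin \(x\in P\)
satisfying \(x^*x\equiv c\) and \(bx\equiv0\).
\end{lemma}

\begin{proof}
We first assume that \(c(\lambda,t)\) vanishes whenever \(\lambda\) is an even
integer. For \(j\geq1\), let \(Y_j=[2j,2j+2]\times(\RR\cup\{\infty\})\). We
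regard \(b\) and \(c\) as functions on \(Y_j\) that vanish at \(t=\infty\).
When \(j\) is large, all their values there have rank \(\leq1/3\), and then
all the values of \(e=(1/j-b)_+\) have rank \(\geq2/3\). By
Proposition~\ref{compare}, there is \(x_j\in\overline{e\,\C(Y_j;\Z)}\) with
\(x_j^*x_j=(c-1/j)_+\). We put \(x_j=0\) for the remaining \(j\geq0\).

Each \(x_j\) vanishes wherever \(c\) does and has norm at most
\(\lVert c\rVert^{1/2}\). So the functions \(x_j\) glue to an element
\(x\in P\). It is thin and satisfies \(x^*x\equiv c\). The element \(e\) is
supported where \(b\leq1/j\), which gives
\(\lVert bx_j\rVert\leq\lVert x_j\rVert/j\). Hence \(bx\equiv0\). The same
argument works with odd integers in place of even ones.

In general, choose a continuous function \(\phi\colon[0,\infty)\to[0,1]\) that
is \(0\) at even integers and \(1\) at odd integers. The special case gives a
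thin \(y\) with \(y^*y\equiv\phi c\) and \(by\equiv0\). Applied again, it
gives a thin \(z\) with \(z^*z\equiv(1-\phi)c\) and \((b+yy^*)z\equiv0\). By
positivity, the last relation implies \(bz\equiv0\) and \(y^*z\equiv0\).
Therefore, \(x=y+z\) has the required properties.
\end{proof}

We define a \(*\)-homomorphism \(\alpha\colon S\to P\) by
\[
  \alpha(f)(\lambda,t)=f(t-\lambda a).
\]
At \(\lambda=0\), this is \(f\mapsto f\otimes1\). For \(\lambda>0\), the set
\(\{s\mid0<t-\lambda s<1\}\) has measure \(1/\lambda\), so \(\alpha\) takes
thin values. We write \(\bar\alpha\colon S\to P/I\) for the induced map.

\begin{lemma}\label{extend}
There is a \(*\)-homomorphism \(\psi\colon S\otimes\K\to P/I\) satisfying
\(\psi(f\otimes e_{00})=\bar\alpha(f)\).
\end{lemma}

\begin{proof}
Let \(c\) be the image under \(\alpha\) of a strictly positive element of
\(S\), and put \(x_0=c^{1/2}\). Given thin elements \(x_0,\dots,x_{k-1}\), we
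apply Lemma~\ref{move} with \(b=\sum_{l<k}x_lx_l^*\) to get \(x_k\). In this
way, we obtain a sequence satisfying \(x_k^*x_k\equiv c\) and
\(x_k^*x_l\equiv0\) for \(k\neq l\).

From now on, we work in \(P/I\). Let \(x_k=v_kc^{1/2}\) be the polar
decomposition in its bidual. Then \(v_k^*v_l\) is the support projection of
\(c\) when \(k=l\) and is zero otherwise. Each \(\bar\alpha(f)\) is a limit of
elements of the form \(c^{1/2}yc^{1/2}\), and
\(v_kc^{1/2}yc^{1/2}v_l^*=x_kyx_l^*\) lies in \(P/I\). Hence the formula
\[
  \psi(f\otimes e_{kl})=v_k\bar\alpha(f)v_l^*
\]
defines compatible \(*\)-homomorphisms \(\Mat_N(S)\to P/I\). They extend to
\(S\otimes\K\) by continuity. Since \(v_0\) is the support projection of
\(c\), we have \(\psi(f\otimes e_{00})=\bar\alpha(f)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{factor}]
We take the pullback
\[
  E=\{(w,p)\in(S\otimes\K)\times P\mid\psi(w)=p+I\}.
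\]
It is an extension of \(S\otimes\K\) by \(I\), and so it is separable and
nuclear. We put \(\sigma(f)=(f\otimes e_{00},\alpha(f))\) and
\(\pi(w,p)=p(0,-)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
We consider the commutative diagram
\[
\begin{tikzcd}
  F(S\otimes A)\ar[r,"\sigma"]\ar[d]&
  F(E\otimes A)\ar[r,"\pi"]\ar[d]&
  F(\C_0(\RR)\otimes\Z\otimes A)\ar[d]\\
  F(S\otimes A\otimes\K)\ar[r,"\sigma"]&
  F(E\otimes A\otimes\K)\ar[r,"\pi"]&
  F(\C_0(\RR)\otimes\Z\otimes A\otimes\K),
\end{tikzcd}
\]
whose vertical arrows are induced by the corner embedding. Both \(A\) and
\(A\otimes\K\) are \(\Z\)-stable, so both horizontal composites are
equivalences by Lemma~\ref{heq}. Thus the left vertical arrow is a retract of
the middle one.

Since its terms are nuclear, the extension in Theorem~\ref{factor} stays exact
after tensoring with any C*-algebra. Its ideal is a cone and hence is
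contractible. So the middle arrow is identified with
\[
  F(S\otimes\K\otimes A)\to F(S\otimes\K\otimes A\otimes\K).
\]
This is an equivalence, because the corner embedding \(\K\to\K\otimes\K\) is
homotopic to an isomorphism. Hence the left arrow is an equivalence. The cone
extension gives a natural equivalence \(F(S\otimes B)\simeq\Omega F(B)\), so
\(F(A)\to F(A\otimes\K)\) is an equivalence.

Finally, Cuntz's periodicity theorem~\cite{Cuntz} applies to the
\(\K\)-stable homology theory \(F(-\otimes\K)\). Since \(\C_0(\RR^2;A)\) is
also \(\Z\)-stable, we get Bott periodicity for \(F\) at \(A\).
\end{proof}

\begin{remark}
The extension in Theorem~\ref{factor} has a completely positive section, as
its quotient is separable and nuclear. So it suffices for \(F\) to be exact on
semisplit extensions. When \(A\) is separable, it also suffices for \(F\) to
be defined on separable algebras.
\end{remark}

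The construction needs only one suspension, which gives an unstable
consequence. We write \([\![-,-]\!]\) for the set of homotopy classes of
asymptotic morphisms in the sense of Connes--Higson~\cite{ConnesHigson}.

\begin{corollary}\label{etheory}
For a separable \(\Z\)-stable C*-algebra \(A\), the map
\(S\otimes A\to S\otimes A\otimes\K\) is an isomorphism in the asymptotic
homotopy category. Hence, for any separable \(B\), the \(E\)-theory group
\(E(B,A)\) equals \([\![S\otimes B,S\otimes A]\!]\), with no stabilization by
matrices or by \(\K\).
\end{corollary}

\begin{proof}
The map \(\psi\) is an asymptotic morphism from \(S\otimes\K\) to
\(\C_0(\RR)\otimes\Z\). Its restriction to the corner \(S\) is homotopic to
\(f\mapsto f\otimes1\) via \(f(t-s\lambda a)\) for \(s\in[0,1]\). So the
retract argument above applies in the asymptotic homotopy category, with
\(S\otimes\K\), the corner embedding, and \(\psi\) in place of \(E\),
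\(\sigma\), and \(\pi\). The second claim follows from the standard
description \(E(B,A)=[\![S\otimes B,S\otimes A\otimes\K]\!]\).
\end{proof}

\section{Solidified \texorpdfstring{\(K\)}{K}-theory}\label{s:solid}

We follow the conventions of~\cite[Section~2]{AokiSolid}. A condensed spectrum
is a contravariant functor from extremally disconnected sets to spectra that
carries finite disjoint unions to products. For a C*-algebra \(B\), we now
write \(K(B)\) for the condensed spectrum \(T\mapsto K(\C(T;B))\).

We need the following facts, for which see~\cite[Section~2.3]{AokiSolid}
and~\cite[Lecture~VI]{Condensed}: Solidification is exact and symmetric
monoidal, discrete spectra are solid, and the map \(\Sph[[0,1]]\to\Sph\)
solidifies to an equivalence. Here \(\Sph[[0,1]]\) is the free condensed
spectrum on the interval.

\begin{lemma}\label{ishom}
The functor \(B\mapsto K(B)^{\sol}\) is a homology theory.
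\end{lemma}

\begin{proof}
The functor \(\C(T;-)\) preserves short exact sequences of C*-algebras. So the
exactness follows from Theorem~\ref{sw}.

Let \(h\colon B\to\C([0,1];B')\) be a homotopy. A map
\(\gamma\colon T\to[0,1]\) determines a \(*\)-homomorphism
\(\C(T;B)\to\C(T;B')\) that carries \(f\) to \(y\mapsto h(f(y))(\gamma(y))\).
This is natural in the pair \((T,\gamma)\), and therefore defines a map of
condensed spectra
\[
  K(B)\otimes\Sph[[0,1]]\to K(B')
\]
whose restrictions to the endpoints are induced by \(h_0\) and \(h_1\). After
solidification, both endpoint inclusions become inverse to the equivalence
\((K(B)\otimes\Sph[[0,1]])^{\sol}\to K(B)^{\sol}\). Hence \(h_0\) and \(h_1\)
induce homotopic maps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{solid}]
By Theorem~\ref{stable} and Lemma~\ref{ishom}, the map
\(K(A)^{\sol}\to K(A\otimes\K)^{\sol}\) is an equivalence.

Write an extremally disconnected set \(T\) as a cofiltered limit of finite
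sets \(T_i\). Operator \(K\)-theory preserves filtered colimits of
C*-algebras. So Theorem~\ref{sw} shows that
\[
  \varinjlim_iK(\C(T_i;A\otimes\K))\to K(\C(T;A\otimes\K))
\]
is an equivalence. This means that the condensed spectrum \(K(A\otimes\K)\) is
discrete, with underlying spectrum \(K^{\tp}(A)\). In particular, it is
already solid.
\end{proof}

\begin{remark}
The reader who prefers to avoid condensed mathematics can instead consider the
geometric realization \(\lvert K(\C(\Delta^\bullet;B))\rvert\). It is exact in
\(B\) by Theorem~\ref{sw} and homotopy invariant by the usual prism argument.
So the same proof gives
\(\lvert K(\C(\Delta^\bullet;A))\rvert\simeq K^{\tp}(A)\) for every
\(\Z\)-stable C*-algebra \(A\).
\end{remark}

\end{document}
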